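\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[text={6in,8.5in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Hq{\mathbb{H}}
\newcommand\tR{\widetilde{\mathbb{R}}}
\newcommand\CP{\mathbb{CP}^2}
\newcommand\bCP{\overline{\mathbb{CP}}{}^2}
\newcommand\s{\mathfrak{s}}
\newcommand\LE{\mathfrak{LE}}
\newcommand\SWF{\mathit{SWF}}
\newcommand\HF{\mathit{HF}}
\newcommand\CF{\mathit{CF}}
\newcommand\pin{\operatorname{Pin}(2)}
\newcommand\co{\colon\thinspace}
\DeclareMathOperator{\depth}{depth}
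\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\PD}{PD}

\begin{document}

\title{Homology cobordism classes invisible to Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Seiberg-Witten Floer spectrum carries strictly more information about homology cobordism than its chain complex does. Specifically, we construct a $\Z^\infty$ subgroup of the homology cobordism group that is detected by the $\pin$-equivariant spectrum, although its elements are locally trivial in involutive Heegaard Floer homology, are locally trivial for $\pin$-equivariant chains with integer coefficients, and bound simply connected definite manifolds of both signs. Manifolds with these properties can require arbitrarily large $b^+$ in a spin filling. The proof extends the first order treatment of the conjugation symmetry, due to Hendricks and Manolescu, to all finite orders, and gives a construction on knots that raises the order of triviality by one.
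\end{abstract}

\maketitle

\section{Introduction}

In \cite{Spectrum, Triangulations}, Manolescu associated to a homology three-sphere $Y$ a stable homotopy type $\SWF(Y)$ with an action of $G=\pin$. The element $j\in G$ accounts for the conjugation symmetry of the Seiberg-Witten equations. Stoffregen \cite{StoffregenSeifert, StoffregenSums} organized the resulting homology cobordism invariants into a homomorphism
$$\Theta^3_\Z\longrightarrow \LE,$$
where $\LE$ is the group of such homotopy types up to \emph{local equivalence}. He also introduced the coarser relation of \emph{chain local equivalence}, which remembers only the equivariant chain complex. The latter determines the Fr{\o}yshov invariant $\delta$, as well as the invariants $\alpha,\beta,\gamma$ that were used to disprove the triangulation conjecture.

Hendricks and Manolescu \cite{HM} observed that much of this information survives if one keeps track of the conjugation only to first order. Their involutive Heegaard Floer homology is built from the mapping cone of $1+\iota$, where $\iota$ is a homotopy involution of the Heegaard Floer complex. It gives a homomorphism from $\Theta^3_\Z$ to a group $\mathfrak I$ of local classes \cite{HMZ}, and this was enough to find a $\Z^\infty$ summand in $\Theta^3_\Z$ \cite{DHST}.

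One is thus led to ask whether the homotopy type sees any homology cobordism class that Floer homology misses. There are invariants that might do so, namely those coming from equivariant $K$-theory and $KO$-theory \cite{ManolescuK, JLin}. They are hard to calculate, and the most extensive computations we know of are those of Dai, Sasahira and Stoffregen for almost rational plumbings and some of their connected sums \cite{DSS}. We are not aware of an earlier example of a homology sphere that is trivial at the chain level but nontrivial in $\LE$. The known ways of getting past Floer homological local classes use instantons and the Chern-Simons filtration instead; see \cite{Furuta90, Daemi, NST} and, more recently, \cite{MNT}.

In the present paper we answer the question affirmatively, by examples that also escape these instanton invariants. All four-manifolds are smooth, compact and oriented.

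\begin{theorem}\label{thm:main}
There is a sequence of knots in $S^3$ whose $(-1)$-surgeries freely generate a subgroup $\mathcal A\cong\Z^\infty$ of $\Theta^3_\Z$ with the following properties.
\begin{enumerate}[(a)]
\item Each class in $\mathcal A$ has a representative $Y$ such that both $Y$ and $-Y$ bound simply connected, negative definite four-manifolds.
\item Each class in $\mathcal A$ is trivial in the involutive local equivalence group $\mathfrak I$.
\item Each class in $\mathcal A$ is chain locally trivial, with $\Z$ coefficients.
\item The homomorphism $\mathcal A\to\LE$ is injective.
\end{enumerate}
\end{theorem}

The precise meaning of (c) is given in Definition~\ref{def:chain}. By (b) and (c), the correction terms $d,\underline d,\bar d,\alpha,\beta,\gamma,\delta$ all vanish on $\mathcal A$, and they are unchanged when an element of $\mathcal A$ is added to any other class. Fr{\o}yshov's $h$ \cite{Froyshov}, Daemi's $\Gamma$ \cite{Daemi} and the invariants $r_s$ of Nozaki, Sato and Taniguchi \cite{NST} are monotone under simply connected negative definite cobordisms. By (a), they take the same values on $\mathcal A$ as on $S^3$.

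Nevertheless, manifolds of this kind can be very far from bounding a homology ball.

\begin{theorem}\label{thm:fillings}
For every $N>0$ there is a knot $K$ such that $Y=S^3_{-1}(K)$ has properties (a), (b) and (c), and every spin four-manifold $W$ with boundary $Y$ satisfies
$$b^+(W)\geq -\frac{\sigma(W)}{8}+N.$$
\end{theorem}

Our main tool is suggested by the definition in \cite{HM}. A cycle in the mapping cone of $1+\iota$ is a cycle $x$ together with a homotopy from $x$ to $\iota x$. Equivalently, it is an equivariant family of cycles parametrized by the circle, with its antipodal action. We replace the circle by $S^{\nu-1}$, and define the \emph{depth} of $\SWF(Y)$ to be the largest $\nu$ for which the generator of the tower can be chosen in such a family. Thus depth at least $1$ is a non-involutive condition, and depth at least $2$ is the analogue of the involutive one. For our examples, depth at least $3$ is all that chain complexes can see, because $Q^3=0$ in $H^*(BG;\Z_2)$. We will show that the hierarchy continues indefinitely.

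\begin{theorem}\label{thm:depth}
For every $\nu$ there is a knot $K$ such that $Y=S^3_{-1}(K)$ admits a local map $\SWF(Y)\to S^0$ and satisfies $\nu\leq\depth\SWF(Y)<\infty$.
\end{theorem}

The construction is inductive. From a suitable knot $K$ we produce a knot $K'$ and two cobordisms between their $(-1)$-surgeries, one in each direction. The first is negative definite and contains a separating three-sphere, and this forces the depth to go up. The second has $b^+=1$, so it costs only one unit in Furuta's $10/8$ inequality \cite{Furuta}. If we start from a knot for which that inequality gives a strong obstruction, then the obstruction survives as many steps as we like. The knots are described by band moves, although we do not estimate the number of twists in the bands.

Several ingredients are borrowed. Removing characteristic spheres to obtain spin manifolds with lens space ends is a standard device, which appears in orbifold form in \cite{FukumotoFuruta, Acosta}. Borodzik and Hom \cite{BorodzikHom} used complements of rational cuspidal curves as spin cobordisms in involutive Floer theory. Proposition~\ref{prop:ghost} is a version of the ghost lemma from homotopy theory \cite{Christensen}.

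Here is an outline of the paper. Section~\ref{sec:swf} reviews Floer spectra and sets up the cobordism maps that we need. Section~\ref{sec:depth} introduces depth and relates it to chain complexes. The knots are constructed in Section~\ref{sec:knots}. In Section~\ref{sec:hfi} we treat involutive Heegaard Floer homology directly, without assuming any comparison with Seiberg-Witten theory. The three theorems above are proved in Section~\ref{sec:proofs}.

\section{Floer spectra}\label{sec:swf}

\subsection{Local equivalence}
Let $\tR$ be the sign representation of $G/S^1=\Z_2$, and let $\Hq$ be the quaternions. We work in the Spanier-Whitehead category of finite pointed $G$-CW complexes, with suspension by $\R$, $\tR$ and $\Hq$ inverted. We also use the underlying $S^1$-equivariant category. There is an adjunction $[(G/S^1)_+\wedge A,B]_G=[A,B]_{S^1}$, and $[S^0,S^0]_{S^1}\cong\Z$ by the degree on fixed sets.

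An object $X$ is \emph{of type SWF} if $X^{S^1}\simeq S^0$ and $G$ acts freely away from $X^{S^1}$. A $G$-map or an $S^1$-map between such objects is \emph{local} if it restricts to an equivalence on $S^1$-fixed sets. Two objects are \emph{locally equivalent} if there are local $G$-maps in both directions.

If $Y$ is a homology sphere with vanishing Rokhlin invariant, then $\SWF(Y)$ is of type SWF, and $\SWF(S^3)=S^0$. For other spin rational homology spheres one also allows formal suspensions by rational multiples of $\Hq$. For a disjoint union one takes the smash product. The local class of $\SWF(Y)$ is a homology cobordism invariant, and $\SWF(Y_0\#Y_1)$ is locally equivalent to $\SWF(Y_0)\wedge\SWF(Y_1)$; see \cite{Triangulations, StoffregenSums}.

Let $W$ be a connected cobordism from $Y_0$ to $Y_1$, where $Y_0$ and $Y_1$ are unions of rational homology spheres, and suppose $b_1(W)=0$. We use the following facts from \cite{Spectrum, Gluing, Triangulations}; see also \cite{Khandhawit, KLS}.
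\begin{itemize}
\item A $\mathrm{spin}^c$ structure $\s$ on $W$ gives an $S^1$-map
$$\Psi_{W,\s}\co\Sigma^{\frac{c_1(\s)^2-\sigma(W)}{8}\C}\SWF(Y_0)\to\Sigma^{b^+(W)\R}\SWF(Y_1).$$
These maps compose when cobordisms are glued along a boundary component.
\item If $\s$ comes from a spin structure, then $\Psi_{W,\s}$ refines to a $G$-map
$$\Sigma^{-\frac{\sigma(W)}{16}\Hq}\SWF(Y_0)\to\Sigma^{b^+(W)\tR}\SWF(Y_1).$$
\item On $S^1$-fixed sets these maps are, up to equivalence, the inclusion of $S^0$ into the sphere of $b^+(W)$ copies of $\R$ or $\tR$.
\item The Floer spectrum of a lens space is a formal suspension of $S^0$ by a multiple of $\C$, or by a multiple of $\Hq$ in the spin case.
\end{itemize}

\subsection{Characteristic cobordisms}

\begin{definition}
A \emph{characteristic cobordism} is a pair $(W,F)$ as follows. The manifold $W$ is a connected cobordism between homology spheres with $H_1(W;\Z)=0$. The surface $F\subset W$ is a possibly empty union of disjoint oriented spheres of negative self-intersection, and $[F]$ is characteristic. The \emph{index} is
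$$\ind(W,F)=\frac{F\cdot F-\sigma(W)}{16}.$$
We write $\s_F$ for the $\mathrm{spin}^c$ structure with $c_1(\s_F)=\PD[F]$.
\end{definition}

A composition of characteristic cobordisms is again one, and both $\ind$ and $b^+$ are additive. Every homology sphere that we construct will be joined to $S^3$ by a characteristic cobordism of integral index, so its Rokhlin invariant vanishes.

\begin{proposition}\label{prop:char}
A characteristic cobordism $(W,F)$ from $Y_0$ to $Y_1$ induces a $G$-map
$$\Phi_{W,F}\co\Sigma^{\ind(W,F)\Hq}\SWF(Y_0)\to\Sigma^{b^+(W)\tR}\SWF(Y_1)$$
of degree $\pm1$ on $G$-fixed sets, whose underlying $S^1$-map is $\pm\Psi_{W,\s_F}$. If $b^+(W)=0$ and $\ind(W,F)=0$, then $\Phi_{W,F}$ is local.
\end{proposition}

\begin{proof}
Let $D_1,\dots,D_k$ be tubular neighborhoods of the spheres, with Euler numbers $-m_1,\dots,-m_k$, and let $W^\circ$ be their complement. The difference $\s_F-\bar\s_F=\PD[F]$ vanishes on $W^\circ$. Therefore $\s_F|_{W^\circ}$ comes from a spin structure. Also, $b_1(W^\circ)=0$, $b^+(W^\circ)=b^+(W)$ and $\sigma(W^\circ)=\sigma(W)+k$.

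Write $\SWF(\partial D_i,\s_F)=S^{\delta_i\C}$. We can embed $D_i$ in $\#^{m_i}\bCP$ by tubing together the exceptional spheres, and then $\s_F|_{D_i}$ extends with $c_1^2=\sigma=-m_i$. The maps of $D_i$ and of its complement are $S^1$-maps
$$S^{\frac{1-m_i}{8}\C}\to S^{\delta_i\C}\to S^{\frac{1-m_i}{8}\C}$$
of degree $\pm1$ on fixed sets. An $S^1$-map $S^{x\C}\to S^{y\C}$ with nonzero degree on fixed sets can exist only if $x\leq y$. Hence $\delta_i=(1-m_i)/8$, and the map of $D_i$ is an equivalence.

Regard the lens spaces $\partial D_i$ as incoming ends of $W^\circ$, and let $\Phi_{W,F}$ be the $G$-map of $W^\circ$. The multiple of $\Hq$ in its domain is
$$-\frac{\sigma(W)+k}{16}+\sum_i\frac{1-m_i}{16}=\ind(W,F).$$
Gluing the $D_i$ back in identifies its underlying $S^1$-map with $\pm\Psi_{W,\s_F}$.
\end{proof}

\subsection{Furuta's inequality}
We only need the following weak form of the result in \cite{Furuta}.

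\begin{lemma}[Furuta]\label{lem:furuta}
Let $n\in\Z$ and $b\geq0$. If there is a stable $G$-map $f\co S^{n\Hq}\to S^{b\tR}$ of degree $\pm1$ on $G$-fixed sets, then $b\geq2n$.
\end{lemma}

\begin{proof}
The map $f\wedge f$ is represented by a map between spheres of complex representations. The fixed sets of $j$ in these are the $G$-fixed sets. We have $\det(1-j)=2$ on both $\tR\otimes\C$ and $\Hq$. By tom Dieck's character formula \cite[\S9.7]{tomDieck}, the character of the $K$-theoretic degree of $f\wedge f$ takes the value $\pm2^{b-2n}$ at $j$. This value must be an algebraic integer.
\end{proof}

\section{Depth}\label{sec:depth}

\subsection{Definition}
Let $S(\nu\tR)$ be the unit sphere in $\tR^\nu$. This is $S^{\nu-1}$, with $j$ acting antipodally and $S^1$ acting trivially. Let $a\co S^0\to S^{\tR}$ be the inclusion. There are cofiber sequences
\begin{equation}\label{eq:cofiber}
S(\nu\tR)_+\xrightarrow{\ \pi\ }S^0\xrightarrow{\ a^\nu\ }S^{\nu\tR}.
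\end{equation}

\begin{definition}
Let $X$ be of type SWF. The \emph{depth} of $X$ is the supremum of those $\nu\geq1$ for which there is a $G$-map $u\co S(\nu\tR)_+\to X$ whose restriction to a point of $S(\nu\tR)$ is a local $S^1$-map $S^0\to X$. If there is no such $\nu$, the depth is zero.
\end{definition}

For $\nu=2$, the map $u$ amounts to a local $S^1$-map together with a homotopy to its conjugate. This is the spectrum level form of the mapping cone in \cite{HM}; compare the mapping torus in the proof of \cite[Proposition 3.1]{HM}.

\subsection{Properties}

\begin{lemma}\label{lem:basic}
Let $X$ and $X'$ be of type SWF.
\begin{enumerate}[(i)]
\item If there is a local $G$-map $X\to X'$, then $\depth X\leq\depth X'$. In particular, depth depends only on the local class.
\item If $X$ and $X'$ both admit local $G$-maps to $S^0$, then so does $X\wedge X'$, and
$$\depth(X\wedge X')=\min(\depth X,\depth X').$$
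\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by composition. In (ii), the diagonal of $S(\nu\tR)$ gives the inequality $\geq$. The opposite inequality follows from (i), since there are local maps from $X\wedge X'$ to both factors.
\end{proof}

Suppose now that $p\co X\to S^0$ is a local $G$-map, and extend it to a cofiber sequence
$$X\xrightarrow{\ p\ }S^0\xrightarrow{\ \eta\ }T\xrightarrow{\ \partial\ }\Sigma X.$$
The fixed set $T^{S^1}$ is stably contractible. Thus $T$ is equivalent to a desuspension of a finite complex on which $G$ acts freely away from the basepoint.

\begin{lemma}\label{lem:divisible}
For $\nu\geq1$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\depth X\geq\nu$;
\item there is a $G$-map $u\co S(\nu\tR)_+\to X$ with $pu=\pi$;
\item $\eta$ factors through $a^\nu\co S^0\to S^{\nu\tR}$.
\end{enumerate}
Moreover, if $\depth X=\infty$, then there is a local $G$-map $S^0\to X$.
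\end{lemma}

\begin{proof}
Both (ii) and (iii) say that $\eta\pi=0$, and (ii) clearly implies (i).

Conversely, let $u$ be as in the definition of depth. The stable cohomotopy group $[S(\nu\tR)_+,S^0]_G$ is a ring with unit $\pi$, and it acts on $[S(\nu\tR)_+,X]_G$. The element $pu$ restricts to $\pm1$ at a point. The sphere $S(\nu\tR)$ is covered by the $\nu$ invariant open sets $\{x_i\neq0\}$, each of which retracts onto an orbit $G/S^1$. It follows that an element which vanishes at a point has vanishing $\nu$-th power. Hence $pu$ is a unit, and multiplying $u$ by its inverse gives (ii).

If $A$ is a finite free complex and $\nu$ exceeds its dimension, then every $G$-map $A\to S^{\nu\tR}\wedge A$ is null-homotopic, by obstruction theory. Therefore $a^\nu\wedge1_T=0$ for large $\nu$. If the depth is infinite, then (iii) gives $\eta=0$. So $p$ has a section, which is necessarily local.
\end{proof}

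The next result is the mechanism by which we will increase depth.

\begin{proposition}\label{prop:ghost}
Let $\varphi\co X\to X'$ and $p'\co X'\to S^0$ be local $G$-maps. Suppose that the $S^1$-map underlying $\varphi$ factors through $S^0$. Then $\depth X'\geq\depth X+1$.
\end{proposition}

\begin{proof}
Put $p=p'\varphi$, and form the cofiber sequences of $p$ and $p'$. There is a $G$-map $\psi\co T\to T'$ with
$$\psi\eta=\eta',\qquad\partial'\psi=(\Sigma\varphi)\partial.$$

We claim that $\psi$ vanishes as an $S^1$-map. Write $\varphi=vq$, with $S^1$-maps $q\co X\to S^0$ and $v\co S^0\to X'$. Both are local, so $p'v=\pm1$ and $q=\pm p$. In particular $p'$ has an $S^1$-equivariant section, and so $\partial'$ is a split monomorphism of $S^1$-spectra. On the other hand,
$$\partial'\psi=\pm(\Sigma v)(\Sigma p)\partial=0.$$
This proves the claim.

Let $0\leq\nu\leq\depth X$ be finite, and write $\eta=\eta_\nu a^\nu$ with $\eta_\nu\co S^{\nu\tR}\to T$. The $G$-map $\psi\eta_\nu$ is null as an $S^1$-map. By adjunction it vanishes on $S(\tR)_+\wedge S^{\nu\tR}$, so by \eqref{eq:cofiber} it extends over $S^{(\nu+1)\tR}$. Hence $\eta'=\psi\eta_\nu a^\nu$ factors through $a^{\nu+1}$, and Lemma~\ref{lem:divisible} applies.
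\end{proof}

\subsection{Relation to chain complexes}
The reduced chains $C_*(X;\Z)$ form an object in the derived category of differential graded modules over $C_*(G;\Z)$. Smash products correspond to tensor products over $\Z$. The chains of a finite free complex, or of a desuspension of one, form a perfect module. We use the following derived form of Stoffregen's notion.

\begin{definition}\label{def:chain}
A morphism in this derived category is \emph{local} if its cone is perfect. We say that $X$ is \emph{chain locally trivial} if there are local morphisms $\Z\to C_*(X;\Z)$ and $C_*(X;\Z)\to\Z$. A homology sphere is chain locally trivial if its Floer spectrum is.
\end{definition}

Local $G$-maps induce local morphisms. Local morphisms are preserved by composition and by tensoring with the chains of any object of type SWF. Consequently, the chain locally trivial classes form a subgroup of $\Theta^3_\Z$. A local morphism induces an isomorphism in large degrees on the Borel homology of $G$ and of $S^1$, with coefficients in any field. This is why $\alpha,\beta,\gamma$ and $\delta$ cannot distinguish a class in this subgroup from $S^3$, even after a connected sum with another manifold.

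\begin{proposition}\label{prop:chain}
If $X$ admits a local $G$-map $p\co X\to S^0$ and $\depth X\geq3$, then $X$ is chain locally trivial.
\end{proposition}

\begin{proof}
Let $\Z^-$ be the sign module. On chains, $a^3$ is the Euler class $e\in H^3(BG;\Z^-)$ of $3\tR$. Since $H^3(BS^1;\Z)=0$, the transfer shows that $H^3(BG;\Z^-)$ is annihilated by $2$. It therefore injects into mod $2$ cohomology. The reduction of $e$ is $Q^3$, which vanishes in $H^*(BG;\Z_2)=\Z_2[Q,V]/(Q^3)$. Thus $e=0$.

By \eqref{eq:cofiber}, the map $\pi_*\co C_*(S(3\tR)_+)\to\Z$ has a section $s_0$. Choose $u$ with $pu=\pi$, as in Lemma~\ref{lem:divisible}, and put $s=u_*s_0$. Then $p_*s=1$. The cone of $s$ is the fiber of $p_*$, which is perfect. So $s$ and $p_*$ are both local.
\end{proof}

\section{Construction of the knots}\label{sec:knots}

For a knot $K\subset S^3$, write $Y(K)=S^3_{-1}(K)$. Let $Q(K)$ be the two-handle cobordism from $S^3$ to $Y(K)$; its intersection form is $\langle-1\rangle$.

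\subsection{Evenly twisted knots}\label{sec:twist}
Suppose that $c_1\cup\dots\cup c_r$ is an unlink in the complement of a knot $K^+$, with $\lk(c_i,K^+)=0$ for all $i$. Performing $-1/2$ surgery on each $c_i$ turns $K^+$ into another knot $K\subset S^3$. In this situation we say that $K^+$ \emph{untwists} to $K$.

Let $c_i'$ be a $0$-framed parallel copy of $c_i$. Attach $(-1)$-framed two-handles to $Y(K^+)\times[0,1]$ along all the $c_i$ and $c_i'$. Because the linking numbers vanish, the result is a cobordism $P$ from $Y(K^+)$ to $Y(K)$ with intersection form $2r\langle-1\rangle$. The annulus between $c_i$ and $c_i'$, together with the two cores, gives a sphere of self-intersection $-2$. The union $F_P$ of these $r$ spheres is characteristic. Thus
\begin{equation}\label{eq:P}
(P,F_P)\text{ is a characteristic cobordism with }b^+=0\text{ and }\ind=0.
\end{equation}

\begin{definition}
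A knot is \emph{evenly twisted} if it untwists to the unknot, with $r\geq1$.
\end{definition}

If $K$ is evenly twisted, then $P$ is a cobordism from $Y(K)$ to $S^3$. It is simply connected, because it is also built from $S^3$ by attaching two-handles.

\subsection{Removing double points}
An ordinary blow-up removes a double point, but the exceptional sphere meets the resulting surface. We need a variant in which the new characteristic sphere stays out of the way.

\begin{lemma}\label{lem:double}
Let $\Delta$ be a generically immersed surface in a four-manifold. A double point of $\Delta$, of either sign, can be removed by taking a connected sum with $\#^3\bCP$ at that point. The new surface has the same domain as $\Delta$, and the normal Euler numbers of its components are unchanged modulo $2$. It is disjoint from a sphere of self-intersection $-3$ that lies in the new summand and is characteristic there.
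\end{lemma}

\begin{proof}
Let $\ell\subset\C^2$ be a line through the origin. Blow up the origin, and then blow up twice more, each time at the point where the proper transform of $\ell$ meets the latest exceptional curve. The first two exceptional curves become spheres $S_1,S_2$ of self-intersection $-2$. They meet transversely in one point and are disjoint from the proper transform of $\ell$.

Add a point at infinity to $\C^2$. We obtain $\#^3\bCP$, and $\ell$ closes up to a sphere in the class $-e_1-e_2-e_3$. Form the connected sum at the double point of $\Delta$ and at $S_1\cap S_2$. The two Hopf links can be matched, because the unoriented Hopf link is amphichiral. The two sheets of $\Delta$ are then replaced by the punctured spheres $S_1$ and $S_2$, which are disjoint. Each of them contributes $-2$ to a normal Euler number.
\end{proof}

\subsection{Twisting the bands}
Let $\Lambda\subset S^3$ be an oriented link with components $\Lambda_0,\dots,\Lambda_l$, where $l\geq1$. We say that $\Lambda$ is \emph{even} if $\lk(\Lambda_k,\Lambda\setminus\Lambda_k)$ is even for every $k$. A \emph{fusion} of $\Lambda$ is a knot obtained from it by $l$ orientation-preserving band moves. The bands may always be taken to be disjoint and attached to $\Lambda$ itself \cite{KSS}.

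\begin{proposition}\label{prop:bands}
Let $Z$ be a simply connected cobordism from $S^3$ to a homology sphere $Y$. Let $\Lambda\subset S^3$ be an even link that has the unknot as a fusion. Suppose that $\Lambda$ bounds a connected planar surface $\Sigma\subset Z$ whose class in $H_2(Z,S^3)\cong H_2(Z)$ is characteristic and has square zero. Then $\Lambda$ has an evenly twisted fusion $K$ for which there is a characteristic cobordism $(V,F_V)$ from $Y(K)$ to $Y$ with
$$b^+(V)=b^+(Z),\qquad\ind(V,F_V)=-\sigma(Z)/16.$$
\end{proposition}

\begin{proof}
Blow up $Z$ at a point of $\Sigma$, and call the result $Z_1$. We keep the name $\Sigma$ for the proper transform. Its class is characteristic and has square $-1$. The exceptional sphere shows that a meridian of $\Sigma$ is null-homotopic in the complement, so $Z_1\setminus\Sigma$ is simply connected.

Let $\beta_1,\dots,\beta_l$ be bands that fuse $\Lambda$ to the unknot. For $t\in\Z$, let $\beta_i^t$ be the band with the same core that is turned into $\beta_i$ by $-1/t$ surgery on a small circle around it. Thus $\beta_i^t$ differs from $\beta_i$ by $t$ full twists. For $\mathbf t=(t_1,\dots,t_l)$, let $K_{\mathbf t}$ be the fusion along the bands $\beta_i^{t_i}$. We will show that $K_{\mathbf t}$ is slice in a blow-up of $Z_1$, for some $\mathbf t$ with even entries.

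\smallskip
\emph{Step 1: choice of arcs.} The bands, together with a disk for the unknot, give a planar surface $\Sigma_0\subset B^4$ with boundary $\Lambda$. Choose a diffeomorphism $\Sigma_0\to\Sigma$ that is the identity on $\Lambda$. It takes the cores of the bands to disjoint arcs $\alpha_i\subset\Sigma$ that cut $\Sigma$ into a disk.

The closed surface $\widehat\Sigma=\Sigma_0\cup\Sigma$ is characteristic in $B^4\cup Z_1$. We may close up this manifold with a simply connected spin filling of $-Y$. Recall from \cite{FreedmanKirby, Matsumoto} that there is a function $q\co H_1(\widehat\Sigma;\Z_2)\to\Z_2$ with
$$q(x+y)=q(x)+q(y)+x\cdot y,$$
computed as follows. Given a simple closed curve in $\widehat\Sigma$, choose an immersed orientable surface that it bounds, normal to $\widehat\Sigma$ along the curve. Then $q$ is the number of interior intersections with $\widehat\Sigma$, plus the normal Euler number relative to the framing given by $\widehat\Sigma$.

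Using a Seifert surface in $S^3$, we find that
$$q(\Lambda_k)=\lk(\Lambda_k,\Lambda\setminus\Lambda_k)=0\pmod2.$$
Let $\gamma_i\subset\widehat\Sigma$ be the union of $\alpha_i$ and the core of $\beta_i$. Suppose that we compose our diffeomorphism with a Dehn twist about a curve parallel to $\Lambda_k$. If $\beta_i$ has a foot on $\Lambda_k$, then $\gamma_i$ is replaced by $\gamma_i+\Lambda_k$, and $q(\gamma_i)$ changes by $\gamma_i\cdot\Lambda_k=1$. The other curves $\gamma_i$ do not change. The graph whose vertices are the components and whose edges are the bands is a tree, so every mod $2$ function on its edges is a coboundary. We can therefore arrange that $q(\gamma_i)=0$ for all $i$.

\smallskip
\emph{Step 2: compressing disks.} Since $Z_1\setminus\Sigma$ is simply connected, there are generically immersed disks $\Delta_i\subset Z_1$ whose boundaries consist of $\alpha_i$ and the core of $\beta_i$, and whose interiors miss $\Sigma$ and $\partial Z_1$. By Step 1, their normal Euler numbers relative to $\widehat\Sigma$ are even.

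Apply Lemma~\ref{lem:double} to all $\rho$ double points of $\bigcup\Delta_i$. In $Z_2=Z_1\#(\#^{3\rho}\bCP)$ the disks become disjoint and embedded, and their relative Euler numbers are still even. We also get a union $F$ of $\rho$ spheres of self-intersection $-3$, disjoint from $\Sigma$ and from the disks, such that $[\Sigma]+[F]$ is characteristic.

The normal direction to $\alpha_i$ in $\Sigma$ extends to a nowhere vanishing normal field on $\Delta_i$. Use it to thicken $\Delta_i$ to $\Delta_i\times[-1,1]$. The thickened disk meets $\Sigma$ in a neighborhood of $\alpha_i$. It meets $S^3$ in a band $\beta_i^{t_i}$, where $t_i$ is the relative Euler number up to sign, and hence is even. Replace the neighborhood of $\alpha_i$ by $\Delta_i\times\{\pm1\}$, for every $i$. This gives an embedded disk $D\subset Z_2\setminus F$ with boundary $K_{\mathbf t}$, in the same homology class as $\Sigma$.

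\smallskip
\emph{Step 3: the cobordism.} Since $[D]^2=-1$, a neighborhood of $S^3\cup D$ is a copy of $Q(K_{\mathbf t})$. Its complement $V_0$ is a cobordism from $Y(K_{\mathbf t})$ to $Y$. We have $H_1(V_0)=0$, and $H_2(V_0)$ is the orthogonal complement of $[D]$. So $F$ is characteristic in $V_0$, and
$$b^+(V_0)=b^+(Z),\qquad\sigma(V_0)=\sigma(Z)-3\rho,\qquad F\cdot F=-3\rho.$$
Hence $\ind(V_0,F)=-\sigma(Z)/16$.

Finally, put $t_i'=\max(t_i,2)$ and $K=K_{\mathbf t'}$. Using parallel copies of the circles around the bands, we see that $K$ untwists both to the unknot and to $K_{\mathbf t}$. Let $V$ be the composition of $V_0$ with the cobordism \eqref{eq:P} from $Y(K)$ to $Y(K_{\mathbf t})$.
\end{proof}

\subsection{The first knot}

\begin{proposition}\label{prop:base}
Let $d\geq9$ with $d\equiv1\pmod8$. There is an evenly twisted knot $K_0$ and a characteristic cobordism from $Y(K_0)$ to $S^3$ with $b^+=1$ and index $(d^2-1)/16$.
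\end{proposition}

\begin{proof}
The curve $x^d=y^{d-1}z$ in $\CP$ is a sphere with a single singular point, whose link is the torus knot $T=T_{d-1,d}$. Remove a ball around this point and a second ball away from the curve, and blow up $d^2$ points of the curve. The result is a simply connected cobordism $Z$ from $S^3$ to $S^3$, with $b^+(Z)=1$ and $\sigma(Z)=1-d^2$. In $Z$, the knot $T$ bounds a disk whose class $dh-\sum e_i$ is characteristic and has square zero.

The determinant of $T$ is $d$, so its Arf invariant vanishes. Hence a genus $g$ Seifert surface $S$ for $T$ contains disjoint annuli $A_1,\dots,A_g$, each with even framing, whose complement in $S$ is connected and planar. Let $\Lambda$ be the boundary of their union. The union of that complement with the disk, pushed into $Z$, is a connected planar surface bounded by $\Lambda$, in the class $dh-\sum e_i$.

A component of $\partial A_i$ has even linking number with the other component, and zero linking number with $\partial A_k$ for $k\neq i$. So $\Lambda$ is even. A band across each annulus turns $\Lambda$ into an unlink, which can then be fused to the unknot. Now apply Proposition~\ref{prop:bands}.
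\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
Let $K$ be evenly twisted, and let $P$ be the associated cobordism from $Y(K)$ to $S^3$. There is an evenly twisted knot $K'$ with the following properties.
\begin{enumerate}[(i)]
\item The cobordism $N=P\cup_{S^3}Q(K')$ from $Y(K)$ to $Y(K')$ contains a sphere $F_N$ whose class has all coefficients $\pm1$ in the basis given by the handles. In particular, $(N,F_N)$ is a characteristic cobordism with $b^+=0$ and $\ind=0$.
\item There is a characteristic cobordism from $Y(K')$ to $Y(K)$ with $b^+=1$ and $\ind=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Y=Y(K)$ and $Q=Q(K)$. Let $m=2r$ be the number of handles in $P$, and let $e_1,\dots,e_m\in H_2(P)$ be their classes. Let $\overline Q$ be the cobordism from $Y$ to $S^3$ given by a $0$-framed two-handle along a meridian $\mu$ of $K$. This is $Q$ upside down, with the opposite orientation.

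\smallskip
\emph{Step 1: a characteristic sphere.} Let $R$ be obtained by attaching to $Y\times[0,1]$ both the handle of $\overline Q$ and the handles of $P$. We look at $R$ in two ways.

If we attach the handle along $\mu$ first, we arrive at $S^3$, where the curves $c_i,c_i'$ form a $(-1)$-framed unlink. Thus $R\cong\overline Q\#(\#^m\bCP)$, and the exceptional spheres $E_1,\dots,E_m$ represent $\pm e_1,\dots,\pm e_m$.

If we attach the handles of $P$ first, then $K$ becomes a $(-1)$-framed unknot. After blowing it down, $\mu$ is a $(+1)$-framed unknot in $S^3$. Thus $R$ is $P$ followed by a twice punctured $\CP$.

Glue $Q$ to the outgoing end of $R$. With $Z=\CP\#Q$, we obtain
$$P\cup_{S^3}Z\ \cong\ (\overline Q\cup_{S^3}Q)\#(\#^m\bCP).$$
In $\overline Q\cup_{S^3}Q$, the two copies of the core of $Q$ form a characteristic sphere of self-intersection zero. This sphere is disjoint from the $E_k$, so its class $g$ lies in $H_2(Z)$. Tube it to all the $E_k$. We get a sphere $F\subset P\cup_{S^3}Z$ in the class
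$$g+\sum_k\epsilon_ke_k,\qquad\epsilon_k=\pm1.$$
We are free to choose the signs $\epsilon_k$, and will do so below.

Make $F$ transverse to the cores of the handles of $P$, and then shrink $P$ towards the union of $Y$ and these cores. After this isotopy, $F\cap P$ consists of parallel copies of the co-cores, and the signed number of copies of each co-core is $\pm1$. Put
$$\Lambda=F\cap S^3,\qquad\Sigma=F\cap Z.$$
The surface $\Sigma$ is a sphere with some disks removed, so it is connected and planar. It represents $g$, which is characteristic in $Z$ and has square zero.

\smallskip
\emph{Step 2: the link $\Lambda$.} The link $\Lambda$ consists of framed parallel copies of the belt circles of $P$. The linking matrix of these framed circles is the identity, because the intersection form of $P$ is minus the identity. Each belt circle occurs an odd number of times in $\Lambda$. It follows that $\Lambda$ is even.

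Let $J_i,J_i'$ be the belt circles of the handles attached along $c_i,c_i'$. The annulus between $c_i$ and $c_i'$ meets each surgery torus in a curve that intersects the new meridian once. So it extends to an annulus $A_i\subset S^3$ with boundary $J_i\cup J_i'$, and these annuli are disjoint. Choose the signs $\epsilon_k$ so that the net orientations of $J_i$ and $J_i'$ in $\Lambda$ agree with the boundary orientation of $A_i$.

Two oppositely oriented copies of the same belt circle cobound an annulus that misses the rest of $\Lambda$. A band across this annulus replaces the pair by a split unknot. Repeating this, we reach the split union of $\bigcup\partial A_i$ and an unlink. A band across each $A_i$ then gives an unlink, which can be fused to the unknot. Thus the unknot is a fusion of $\Lambda$.

\smallskip
\emph{Step 3: conclusion.} The cobordism $Z$ from $S^3$ to $Y$ is simply connected, with $b^+(Z)=1$ and $\sigma(Z)=0$. Proposition~\ref{prop:bands} gives an evenly twisted fusion $K'$ of $\Lambda$ that satisfies (ii).

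The disks $F\cap P$, together with the bands of the fusion, form a disk in $P$ with boundary $K'$, in the class $\sum\epsilon_ke_k$. Its union with the core of $Q(K')$ is the sphere $F_N$. We have $F_N\cdot F_N=-m-1=\sigma(N)$, which proves (i).
\end{proof}

\begin{corollary}\label{cor:sequence}
Let $d\geq9$ with $d\equiv1\pmod8$, and put $n=(d^2-1)/16$. There are evenly twisted knots $K_0,K_1,\dots$ such that, for every $i$,
\begin{enumerate}[(i)]
\item $K_{i+1}$ is related to $K_i$ as in Proposition~\ref{prop:step};
\item there is a characteristic cobordism from $Y(K_i)$ to $S^3$ with $b^+=i+1$ and index $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Start with Proposition~\ref{prop:base} and apply Proposition~\ref{prop:step} repeatedly. For (ii), compose the cobordisms with $b^+=1$.
\end{proof}

\section{Involutive Heegaard Floer homology}\label{sec:hfi}

Here we prove that one application of Proposition~\ref{prop:step} already gives a trivial class in $\mathfrak I$. The argument is the first order case of Proposition~\ref{prop:ghost}. We work over $\Z_2$, and normalize gradings so that the generator $1\in\HF^-(S^3)=\Z_2[U]$ has degree zero.

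We write $f_{W,\s}$ for the cobordism maps on $\HF^-$. They satisfy the composition law and the conjugation formula
$$\iota_*f_{W,\s}=f_{W,\bar\s}\,\iota_*;$$
see \cite[Theorems 3.4 and 3.6]{HolDiskFour} and \cite{HM, Zemke}. If $W$ is a negative definite cobordism between rational homology spheres and $b_1(W)=0$, then $f_{W,\s}$ has degree $(c_1(\s)^2-\sigma(W))/4$ and becomes an isomorphism after inverting $U$ \cite{AbsGraded}.

\begin{lemma}\label{lem:commute}
If $(W,F)$ is a characteristic cobordism, then $f_{W,\s_F}$ commutes with $\iota_*$.
\end{lemma}

\begin{proof}
We must show that $f_{W,\s_F}=f_{W,\bar\s_F}$. One passes from $\s_F$ to $\bar\s_F$ by subtracting the Poincar\'e duals of the spheres in $F$, one at a time. Each such change conjugates the $\mathrm{spin}^c$ structure on the disk bundle $D$ around one sphere, and leaves it alone outside $D$.

Factor $W$ through $Y_0\#\partial D$, where $Y_0$ is the incoming end. The first factor is the boundary connected sum of $Y_0\times[0,1]$ with $D$. Since $\partial D$ is a lens space, the map of this factor is the tensor product of the identity with the map $\Z_2[U]\to\Z_2[U]$ induced by $D$. The latter is nonzero and homogeneous, so it is determined by its degree, which is unchanged by conjugation. The second factor is not affected.
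\end{proof}

\begin{proposition}\label{prop:hfi}
For $K'$ as in Proposition~\ref{prop:step}, the class of $Y(K')$ in $\mathfrak I$ is trivial.
\end{proposition}

\begin{proof}
An $\iota_*$-invariant, non-torsion class of degree zero in $\HF^-(Y)$ determines a local map from the trivial $\iota$-complex to $(\CF^-(Y),\iota)$. Reversing orientation dualizes the $\iota$-complex \cite{HMZ}. So it suffices to find such a class for each of $Y(K')$ and $-Y(K')$.

Since $K'$ is evenly twisted, \eqref{eq:P} gives a characteristic cobordism from $Y(K')$ to $S^3$ with $b^+=0$ and index zero. View it as a cobordism from $S^3$ to $-Y(K')$. By Lemma~\ref{lem:commute}, the image of $1$ is a class of the required kind.

For $Y(K')$, let $x\in\HF^-(Y(K))$ be the image of $1$ under the map of $Q(K)$, taken with a $\mathrm{spin}^c$ structure that has $c_1^2=-1$. Both $x$ and $\iota_*x$ are non-torsion and have degree zero. Equip $N=P\cup Q(K')$ with $\s_{F_N}$. Then $f_N=f_{Q(K')}f_P$, and both factors have degree zero. The only nonzero class of degree zero in $\HF^-(S^3)$ is $1$, so $f_P(x)=f_P(\iota_*x)=1$. Using Lemma~\ref{lem:commute}, we get
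$$\iota_*f_N(x)=f_N(\iota_*x)=f_{Q(K')}(1)=f_N(x).$$
The class $f_N(x)$ is non-torsion and has degree zero, as required.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Fix $d$ and $n=(d^2-1)/16$, and let $K_i$ be the knots from Corollary~\ref{cor:sequence}. Put $Y_i=Y(K_i)$ and $X_i=\SWF(Y_i)$. By Proposition~\ref{prop:char}, we have the following $G$-maps:
\begin{itemize}
\item local maps $p_i\co X_i\to S^0$, from \eqref{eq:P};
\item local maps $\varphi_i\co X_i\to X_{i+1}$, from Proposition~\ref{prop:step}(i);
\item maps $h_i\co\Sigma^{n\Hq}X_i\to S^{(i+1)\tR}$ of degree $\pm1$ on $G$-fixed sets, from Corollary~\ref{cor:sequence}(ii).
\end{itemize}

\begin{proposition}\label{prop:summary}
We have $\depth X_i\geq i$. If $2n>i+1$, then $\depth X_i<\infty$. If $i\geq3$, then $Y_i$ has properties (a), (b) and (c) of Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
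The $S^1$-map underlying $\varphi_i$ is, up to sign, the map of $N=P\cup_{S^3}Q(K_{i+1})$ with the $\mathrm{spin}^c$ structure $\s_{F_N}$. On each of the two pieces we have $b^+=0$ and $c_1^2=\sigma$. By the gluing theorem, this map factors through $\SWF(S^3)=S^0$, with no suspension. Proposition~\ref{prop:ghost} gives $\depth X_{i+1}\geq\depth X_i+1$, and the first claim follows.

If $\depth X_i=\infty$, then Lemma~\ref{lem:divisible} gives a local $G$-map $S^0\to X_i$. Composing with $h_i$, we get a $G$-map $S^{n\Hq}\to S^{(i+1)\tR}$ of degree $\pm1$ on $G$-fixed sets. Lemma~\ref{lem:furuta} then says that $i+1\geq2n$.

The manifold $Y_i$ bounds the trace of the surgery on $K_i$, and $-Y_i$ bounds $P\cup B^4$. Both are simply connected and negative definite, which proves (a). Property (b) is Proposition~\ref{prop:hfi}, and (c) follows from Proposition~\ref{prop:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
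Choose $d$ so large that $2n>\nu+1$, and take $K=K_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fillings}]
Choose $d$ so that $2n-4\geq N$, and take $K=K_3$. Let $W$ be a spin four-manifold with boundary $Y_3$. By surgery on loops we can make $b_1(W)=0$, keeping $W$ spin and leaving $b^+$ and $\sigma$ unchanged. The Rokhlin invariant of $Y_3$ vanishes, so $16$ divides $\sigma(W)$. Remove a ball from $W$, and compose its $G$-map with $h_3$. This gives a $G$-map
$$S^{(n-\sigma(W)/16)\Hq}\to S^{(b^+(W)+4)\tR}$$
of degree $\pm1$ on $G$-fixed sets. By Lemma~\ref{lem:furuta}, we have $b^+(W)+4\geq2n-\sigma(W)/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Proposition~\ref{prop:summary} repeatedly. At each stage we first choose $i\geq3$ larger than all the depths obtained so far, and then choose $d$ with $2n>i+1$. This produces homology spheres $M_1,M_2,\dots$, each a $(-1)$-surgery on a knot, with the following features. They have properties (a), (b) and (c); their Floer spectra admit local $G$-maps to $S^0$; and the depths $\nu_k=\depth\SWF(M_k)$ are finite and strictly increasing.

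Let $\mathcal A$ be the subgroup that they generate. Properties (a), (b) and (c) are preserved by connected sum and by reversal of orientation, so they hold throughout $\mathcal A$.

It remains to show that the $M_k$ are linearly independent in $\LE$. A nontrivial relation can be written as
$$\sum_{k\in I}n_k[M_k]=\sum_{k\in I'}n_k[M_k],$$
where all $n_k>0$, and where $I$ and $I'$ are disjoint finite sets, not both empty. By Lemma~\ref{lem:basic}, the depth of the left hand side is $\min_{k\in I}\nu_k$ and that of the right hand side is $\min_{k\in I'}\nu_k$. Here the empty sum is $S^0$, whose depth is infinite. These two values are different, because the $\nu_k$ are finite and distinct. This is a contradiction, since depth is an invariant of the local class.
\end{proof}

\begin{remark}
Proposition~\ref{prop:chain} used only the vanishing of a power of the Euler class of $\tR$ in cohomology. In equivariant $K$-theory this class is not nilpotent, which is what allows Lemma~\ref{lem:furuta} to detect the manifolds $Y_i$. Theorem~\ref{thm:depth} says that the same phenomenon persists at every order. For no fixed $\nu$ does triviality of the conjugation symmetry up to order $\nu$ imply triviality in $\LE$.
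\end{remark}

\end{document}
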